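\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Cop}{\mathcal{COP}}
\newcommand{\FJ}{Farrell--Jones}
\DeclareMathOperator*{\colim}{colim}
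\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\pt}{pt}

\title[Buildings and the Farrell--Jones Conjecture]{Actions on Buildings and the Farrell--Jones Conjecture in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Farrell--Jones Conjecture, Bruhat--Tits buildings, smooth mod $p$ representations, Nil-groups.}
\subjclass[2020]{19D35, 18F25, 22E50, 20E42}

\begin{document}

\begin{abstract}
We prove the $K$-theoretic \FJ\ Conjecture for smooth representations of reductive $p$-adic groups over an arbitrary Noetherian ring: the $K$-theory of the derived category of representations of finite type is assembled from the compact open subgroups. Bartels and L\"uck proved this for uniformly regular rings containing $\Q$. Our result includes coefficients of characteristic $p$. It holds for all closed subgroups of general linear groups over non-archimedean local fields, for their finite covers and for groups over the finite adeles. As an application, $K_0$ of the mod $p$ representations of $\GL_n(F)$ is free on the compactly induced Serre weights, and we determine all higher $K$-groups rationally.
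\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The \FJ\ Conjecture aims to compute the algebraic $K$-theory attached to a group from that of small subgroups. Its prototype is Waldhausen's Mayer--Vietoris sequence for a group acting on a tree, which is exact up to Nil-groups \cite{Wal78}. For acylindrical actions, Knopf \cite{Kno17} located these Nil-groups at the boundary of the tree. She compactified the tree in the observers' topology, proved the conjecture relative to the stabilisers of vertices and of lines, and expressed the Nil-groups through the latter.

The higher rank counterparts of trees are Bruhat--Tits buildings, and the groups that naturally act on them are totally disconnected rather than discrete. For such a group $G$ one studies smooth representations over a ring $R$, and one hopes for a Mayer--Vietoris principle in terms of the compact open subgroups. For reductive $G$ over a local field of residue characteristic $p$, and $R=\C$, the group $K_0$ was determined rationally by Dat \cite{Dat00}. Bartels and L\"uck \cite{BL23a,BL23b} proved the full statement, integrally and in all degrees, for reductive groups and their closed subgroups. They work with the Hecke algebra over a uniformly regular ring containing $\Q$.

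This leaves out modular representations, and in particular the case where $R$ has characteristic $p$, which is the setting of the mod $p$ Langlands programme. In that case there is no $R$-valued Haar measure and no averaging over compact open subgroups. Nor is there a finiteness theory to replace them: for split semisimple groups of rank at least two, the augmented Iwasawa algebra is not coherent \cite{Tim23}. We prove the conjecture without any restriction on the characteristic.\par\medskip

Let $R$ be a left Noetherian ring. Denote by $\cD(G;R)$ the thick subcategory of the derived $\infty$-category of smooth $R[G]$-modules generated by the compactly induced representations $\ind_U^G W$. Here $U$ is compact open and $W$ is finitely generated over $R$. Let $\Or_\Cop(G)$ be the category of $G$-sets $G/U$ with $U$ compact open.

\begin{mainthm}\label{thm:A}
Let $G$ be a totally disconnected group that admits a proper continuous homomorphism to a product $\GL_{n_1}(F_1)\times\dots\times\GL_{n_r}(F_r)$, where the $F_s$ are non-archimedean local fields. More generally, let $G$ be an increasing union of open subgroups of this kind. Then, for every left Noetherian ring $R$, the assembly map
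\[
\hocolim_{G/U\in\Or_\Cop(G)} K(\cD(U;R))\longrightarrow K(\cD(G;R))
\]
is an equivalence of spectra.
\end{mainthm}

The theorem applies to all linear algebraic groups over non-archimedean local fields, to their closed subgroups and finite covers, and to linear algebraic groups over the finite adeles of a global field. The terms on the left are the $K$-theory spectra of the abelian categories of smooth $R[U]$-modules that are finitely generated over $R$. In particular, the negative $K$-groups of $\cD(G;R)$ vanish, and $K_0$ is the colimit of the Grothendieck groups of the compact open subgroups.

The category $\cD(G;R)$ is a familiar one in the cases of interest, see Remark~\ref{rem:cases}.
\begin{itemize}
\item If $R$ is regular and contains $\Q$, it consists of the perfect complexes over the Hecke algebra. Here Theorem~\ref{thm:A} gives a new proof of the computation of Bartels and L\"uck.
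\item If $G$ is reductive and $R$ is commutative with $p$ invertible, it consists of the bounded complexes with finitely generated cohomology.
\item If $G=\GL_n(\Q_p)$ with $p>n+1$ and $R$ is a field of characteristic $p$, it consists of the compact objects in the derived category of smooth representations.
\end{itemize}

In characteristic $p$ the left hand side of Theorem~\ref{thm:A} only involves finite groups. For the general linear group we obtain the following computation.

\begin{mainthm}\label{thm:B}
Let $F$ be a non-archimedean local field with ring of integers $\cO$ and residue field $\F_q$ of characteristic $p$. Let $G=\GL_n(F)$ and $k=\overline{\F}_p$.
\begin{enumerate}[a)]
\item The group $K_0(\cD(G;k))$ is free abelian on the classes $[\ind_{\GL_n(\cO)}^G\sigma]$, where $\sigma$ runs through the $q^{n-1}(q-1)$ irreducible representations of $\GL_n(\F_q)$ over $k$.
\item For all $a\geq 0$,
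\[
\dim_\Q K_a(\cD(G;k))\otimes\Q=\sum_{f}\binom{\nu(f)}{a}.
\]
The sum runs over the monic $f\in\F_q[t]$ of degree $n$ with $f(0)\neq0$, and $\nu(f)$ is the number of distinct monic irreducible factors of $f$.
\end{enumerate}
\end{mainthm}

The representations $\sigma$ in a) are the Serre weights. For $F$ of characteristic zero they also index the irreducible components of the reduced Emerton--Gee stack \cite{EG23}.\par\medskip

The proof of Theorem~\ref{thm:A} keeps the outline of \cite{Kno17}: compactify the building, transfer to the compactification, and find the Nil-terms at the boundary. The difference is that our compactification is a non-Hausdorff spectral space whose basic open sets are convex. This allows us to replace flow spaces and controlled algebra by localisation sequences for categories of sheaves.

Several ingredients come from elsewhere. Adding lattices of smaller rank to the building is due to Werner \cite{Wer01}, and the contractibility of convex sets of lattices is well known, cf.~\cite{KT06}. The use of sheaves on a compact space in the study of assembly maps goes back to work of Bartels, Efimov and Nikolaus; see \cite{KNP24}, and \cite{Leh26} for non-Hausdorff spaces. The vanishing of Nil-terms by d\'evissage is Waldhausen's argument, used here in the setting of \cite{KK24}. We also rely on the \FJ\ Conjecture for $\Z^j$ with coefficients in stable $\infty$-categories \cite{BKW21}.

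We do not treat arbitrary totally disconnected groups. We also do not treat projective modules over non-regular Hecke algebras, where Nil-terms can survive.\par\medskip

Section~\ref{sec:background} formulates the conjecture and states the three general tools we need. Section~\ref{sec:compactification} constructs the compactification, and Section~\ref{sec:stabilisers} describes the subgroups to which it reduces the problem. Theorem~\ref{thm:A} is deduced from the three tools in Section~\ref{sec:proofA}, and Theorem~\ref{thm:B} follows in Section~\ref{sec:proofB}. The tools themselves are proved in Sections~\ref{sec:inheritance}--\ref{sec:nil}.\par\smallskip

\noindent\textbf{Conventions.}
A \emph{td-group} is a second countable, locally compact, totally disconnected Hausdorff group. The left Noetherian ring $R$ is fixed and often omitted from the notation. Colimits of small stable $\infty$-categories are formed among idempotent complete ones. We write $K$ for non-connective $K$-theory. It commutes with filtered colimits, and it sends sequences that are Verdier sequences up to idempotent completion to cofibre sequences \cite{BGT13}.

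\section{Background on the \FJ\ Conjecture}\label{sec:background}

Let $G$ be a td-group. As for discrete groups, the conjecture has good inheritance properties only after allowing coefficients. Our coefficients are spaces.

\begin{definition}
A \emph{$G$-space} is a sober space with a continuous $G$-action whose quasi-compact open subsets form a basis closed under binary intersections. A \emph{smooth $G$-set} is a discrete $G$-space.
\end{definition}

Locally profinite spaces and spectral spaces with continuous actions are examples. The class of $G$-spaces is closed under finite products and under passing to open or closed invariant subsets. The stabiliser of a quasi-compact open subset is an open subgroup.

Let $\Sh(G,Y)$ be the category of equivariant sheaves of $R$-modules on a $G$-space $Y$, where the action on the \'etale space is required to be continuous. This is a Grothendieck abelian category in which exactness is tested on stalks. For $Y=\pt$ it is the category of smooth representations.

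A map $f\colon S\to S'$ of smooth $G$-sets induces a functor
\[
f_!\colon\Sh(G,S\times Y)\to\Sh(G,S'\times Y)
\]
by summing over the fibres. It is exact and left adjoint to the exact functor $f^*$. For an open subgroup $U$ we identify $\Sh(G,G/U\times Y)$ with $\Sh(U,Y)$, and we write $\ind_U^G$ for the functor induced by $G/U\to\pt$.

\begin{definition}
A \emph{basic sheaf} on $Y$ is a sheaf of the form $\ind_U^G W_A$, where
\begin{itemize}
\item $U\leq G$ is compact open,
\item $A\subset Y$ is quasi-compact, open and $U$-invariant,
\item $W$ is a smooth $R[U]$-module that is finitely generated over $R$,
\end{itemize}
and $W_A$ is the constant sheaf on $A$ extended by zero. We denote by $\cD(G,Y)$ the thick subcategory of the derived $\infty$-category of $\Sh(G,Y)$ generated by the basic sheaves.
\end{definition}

Thus $\cD(G,\pt)=\cD(G;R)$. A quasi-compact subset of $S\times Y$ meets only finitely many of the sets $\{s\}\times Y$. It follows that $f_!$ sends basic sheaves to finite sums of basic sheaves. We obtain a functor
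\[
\mathbf K_Y(S):=K(\cD(G,S\times Y))
\]
from smooth $G$-sets to spectra, which turns disjoint unions into sums.

All functors between the categories $\cD(G,Y)$ in this paper come from functors on chain complexes that preserve quasi-isomorphisms. They commute with the functors $f_!$ by the canonical isomorphisms for direct sums. So all coherence is already present at the level of ordinary categories, and we will not comment on it again.

Call a smooth $G$-set $S$ \emph{universal} if its stabilisers are compact and every compact open subgroup of $G$ fixes a point of $S$. Any two universal sets admit $G$-maps in both directions, so their \v Cech nerves $S^{\bullet+1}$ are equivariantly simplicially homotopy equivalent. These nerves are models for the classifying space $E_\Cop G$ of the family of compact open subgroups. Hence
\[
|\mathbf K_Y(S^{\bullet+1})|\simeq H^G(E_\Cop G;\mathbf K_Y)\simeq\hocolim_{G/U\in\Or_\Cop(G)}\mathbf K_Y(G/U),
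\]
with equivariant homology as in \cite{DL98}.

\begin{definition}
Let $\Wh(G,Y)$ be the cofibre of the assembly map $|\mathbf K_Y(S^{\bullet+1})|\to\mathbf K_Y(\pt)$ for a universal set $S$. We say that $G$ satisfies the \emph{\FJ\ Conjecture over $R$} if $\Wh(G,\pt)\simeq0$.
\end{definition}

If $G$ is compact, then $\pt$ is universal and $\Wh(G,Y)\simeq0$ for all $Y$. Both $\cD(G,-)$ and $\Wh(G,-)$ turn disjoint unions of $G$-spaces into sums.

\subsection{Inheritance properties}

\begin{proposition}\label{prop:inherit}\leavevmode
\begin{enumerate}[a)]
\item Let $H\leq G$ be closed and let $Y$ be an $H$-space. Then
\[
\cD(G,G\times_HY)\simeq\cD(H,Y)\quad\text{and}\quad\Wh(G,G\times_HY)\simeq\Wh(H,Y).
\]
\item Let $G$ be the union of an increasing sequence of open subgroups $G_i$. Then induction gives equivalences
\[
\colim_i\cD(G_i,Y)\simeq\cD(G,Y)\quad\text{and}\quad\colim_i\Wh(G_i,Y)\simeq\Wh(G,Y).
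\]
\item Let $O\subset Y$ be open and $G$-invariant. Then there is a cofibre sequence
\[
\Wh(G,O)\to\Wh(G,Y)\to\Wh(G,Y\setminus O).
\]
\end{enumerate}
\end{proposition}

\subsection{A geometric condition}

Let $\cB$ be a finite-dimensional ordered simplicial complex with an order preserving $G$-action that has open stabilisers.

\begin{definition}\label{def:acyclic}
An \emph{acyclic compactification} of $\cB$ is a quasi-compact $G$-space $X$ together with a $G$-map $\sigma\mapsto x_\sigma$ from the set of simplices of $\cB$ to $X$ such that the following holds.
\begin{enumerate}[a)]
\item For every open $A\subset X$, the set $\cB_A:=\{\sigma\mid x_\sigma\in A\}$ is a subcomplex.
\item The complex $\cB$ is acyclic. Moreover, $X$ has a $G$-invariant basis of quasi-compact open sets $A$, closed under binary intersections, for which $\cB_A$ is empty or acyclic.
\end{enumerate}
\end{definition}

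\begin{proposition}\label{prop:transfer}
If $X$ is an acyclic compactification, then $\Wh(G,Y)$ is a retract of $\Wh(G,Y\times X)$ for every $G$-space $Y$.
\end{proposition}

\subsection{A vanishing criterion}

\begin{proposition}\label{prop:vanish}
Let $G^0\leq G$ be an open normal subgroup such that $G/G^0$ is free abelian of finite rank. Suppose that $G^0$ is the union of an increasing sequence of open subgroups $G_i$. Let $Y$ be a $G$-space that admits, for every $i$, a continuous $G_i$-map to a smooth $G_i$-set with compact stabilisers. Then $\Wh(G,Y)\simeq0$.
\end{proposition}

\section{A spectral compactification of the building}\label{sec:compactification}

Let $F$ be a non-archimedean local field with ring of integers $\cO$ and uniformiser $\pi$. Let $V$ be an $F$-vector space of finite dimension $m\geq1$ and put $\Gamma=\GL(V)$. A \emph{lattice} is a compact open $\cO$-submodule of $V$.

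Let $\cB$ be the ordered simplicial complex whose $a$-simplices are the sequences of lattices
\[
M_0\supsetneq M_1\supsetneq\dots\supsetneq M_a\supseteq\pi M_0 .
\]
This is the extended building of $\Gamma$. It has dimension $m$, and the stabilisers of its simplices are compact open.

\begin{lemma}\label{lem:convex}
Let $\cL$ be a non-empty set of lattices that is closed under sums and under multiplication by $\pi^{\pm1}$. Then the full subcomplex of $\cB$ spanned by $\cL$ is contractible. In particular, $\cB$ is a model for $E_\Cop\Gamma$.
\end{lemma}

\begin{proof}
Fix $L\in\cL$ and put $r_j(M)=M+\pi^jL$ for $j\in\Z$ and $M\in\cL$. For a simplex as above and $0\leq b\leq a$ we have
\[
r_jM_0\supseteq\dots\supseteq r_jM_b\supseteq r_{j+1}M_b\supseteq\dots\supseteq r_{j+1}M_a\supseteq\pi\, r_jM_0 .
\]
So the $r_j$ are simplicial maps, and the usual triangulation of the prism gives a homotopy from $r_j$ to $r_{j+1}$. On a given finite subcomplex, $r_j$ is the inclusion for $j\gg0$ and is constant for $j\ll0$. This proves contractibility. For the last claim, let $\cL$ be the set of lattices fixed by a compact open subgroup.
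\end{proof}

\begin{definition}
A \emph{chain} in $V$ is a non-empty set $x$ of non-zero finitely generated $\cO$-submodules of $V$ that is totally ordered by inclusion and satisfies $\pi x=x$. Let $X$ be the set of all chains.
\end{definition}

All members of a chain $x$ span the same subspace $V_x$, and they fall into at most $\dim V_x$ homothety classes. So $x$ is isomorphic to $\Z$ as an ordered set. For every lattice $L$ there is a largest member $x_L$ of $x$ contained in $L$. The $\Gamma$-orbit of $x$ is determined by the lengths of the successive quotients in one period, so $\Gamma$ has finitely many orbits on $X$.

We give $X$ the topology generated by the sets
\[
X(L,L'):=\{x\in X\mid x_L\subset L'\}
\]
for lattices $L$ and $L'$. Thus $x\in X(L,L')$ if and only if every member of $x$ contained in $L$ is also contained in $L'$. These sets have open stabilisers, so $\Gamma$ acts continuously. The \emph{patch topology} is the topology generated by the sets $X(L,L')$ and their complements. It is second countable.

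For $m=2$, the points of $X$ are the vertices, edges and ends of the Bruhat--Tits tree, and the sets $X(L,L')$ are subtrees together with their ends. The topology is thus a relative of the observers' topology.

\begin{lemma}\label{lem:order}
Let $x,y\in X$. Then $y$ lies in every open set containing $x$ if and only if $y\subset x$.
\end{lemma}

\begin{proof}
If $y\subset x$ and $x\in X(L,L')$, then clearly $y\in X(L,L')$.

Conversely, suppose there is $N\in y\setminus x$. Fix a lattice $L_0$ and put $L_j=N+\pi^jL_0$. The modules $x_{L_j}$ decrease with $j$. If all of them contained $N$, they would be eventually constant, with value contained in $\bigcap_jL_j=N$. This would give $N\in x$. Hence $N\not\subset x_{L_j}$ for some $j$. For $i$ large, the lattice $L'=x_{L_j}+\pi^iL_0$ does not contain $N$ either. Then $X(L_j,L')$ contains $x$ but not $y$.
\end{proof}

\begin{lemma}\label{lem:spectral}
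The space $X$ is spectral, and the finite intersections of the sets $X(L,L')$ form a basis of quasi-compact open sets.
\end{lemma}

\begin{proof}
Fix a lattice $L_0$. Its submodules form a profinite set, namely the limit over $j$ of the sets of submodules of $L_0/\pi^jL_0$. Let $P$ be the set of tuples of submodules
\[
L_0\supseteq M_0\supseteq\dots\supseteq M_{m-1}\supseteq\pi M_0\qquad\text{with }M_0\not\subset\pi L_0 .
\]
These are closed conditions, so $P$ is profinite. Sending a tuple to the chain $\{\pi^jM_a\}_{j,a}$ defines a map $P\to X$. It is surjective: for a given chain $x$ take $M_0=x_{L_0}$.

The preimage of $X(L,L')$ is defined by the implications
\[
\pi^jM_a\subset L\ \Longrightarrow\ \pi^jM_a\subset L'\qquad(j\in\Z,\ 0\leq a<m).
\]
Each of them is a clopen condition. Since $M_a\subset L_0$ and $M_a\not\subset\pi^2L_0$, all but finitely many of them hold on all of $P$. So $P\to X$ is continuous for the patch topology, which is therefore compact. It is Hausdorff by Lemma~\ref{lem:order}.

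A $T_0$-topology generated by clopen subsets of a compact Hausdorff space is spectral, and these subsets and their finite intersections are quasi-compact in it \cite[Proposition~7]{Hoc69}. This gives the claim, and our patch topology is the usual one of the spectral space $X$.
\end{proof}

\begin{lemma}\label{lem:acyclic}
For a simplex $\sigma=(M_0,\dots,M_a)$ of $\cB$ let $x_\sigma$ be the chain $\{\pi^jM_b\}_{j,b}$. Then $X$ is an acyclic compactification of $\cB$.
\end{lemma}

\begin{proof}
If $\tau$ is a face of $\sigma$, then $x_\tau\subset x_\sigma$. So condition a) of Definition~\ref{def:acyclic} follows from Lemma~\ref{lem:order}.

Let $A$ be a finite intersection of sets $X(L_i,L_i')$. Then $\cB_A$ is the full subcomplex spanned by those lattices $M$ for which $\pi^jM\subset L_i$ implies $\pi^jM\subset L_i'$, for all $i$ and $j$. This set of lattices is closed under sums and under multiplication by $\pi^{\pm1}$. So condition b) follows from Lemmas~\ref{lem:convex} and~\ref{lem:spectral}.
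\end{proof}

\begin{lemma}\label{lem:strata}
Every non-empty closed $\Gamma$-invariant subset $Z\subset X$ contains a point $x$ such that $\Gamma x$ is open in $Z$ and $\Gamma/\Gamma_x\to\Gamma x$ is a homeomorphism.
\end{lemma}

\begin{proof}
Among the points $x\in Z$ for which $\dim V_x$ is maximal, choose one with the fewest homothety classes.

We first show that $\Omega x$ is a patch neighbourhood of $x$ in $Z$ for every neighbourhood $\Omega$ of $1\in\Gamma$. Let $x_i\to x$ be a sequence in $Z$ that converges in the patch topology. It suffices to show that a subsequence has the form $x_i=g_ix$ with $g_i\to1$.

Lift the $x_i$ to tuples $(M_a^i)_a\in P$. After passing to a subsequence, these converge to a tuple $(M_a)_a$ that represents $x$. Every vector in a basis of $M_0$ is a limit of vectors in the $M_0^i$. So there are $g_i\to1$ with $g_iM_0\subset M_0^i$ for large $i$. Replacing $M_a^i$ by $g_i^{-1}M_a^i$ does not affect convergence. We may therefore assume $V_x\subset V_{x_i}$, and then $V_x=V_{x_i}$ by maximality.

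Choose $j$ such that $\pi^j(L_0\cap V_x)\subset\pi M_a$ for all $a$. For large $i$ we have $M_a^i+\pi^jL_0=M_a+\pi^jL_0$. Intersecting with $V_x$ gives $M_a^i+\pi^j(L_0\cap V_x)=M_a$. So $M_a^i=M_a$ by Nakayama's lemma, as required.

The orbit map is patch continuous, because the sets $X(L,L')$ have open stabilisers. It therefore identifies $\Gamma/\Gamma_x$ with a patch open subset of $Z$. By the choice of $x$, no proper subchain of a point of $\Gamma x$ lies in $Z$. By Lemma~\ref{lem:order}, every subset of $\Gamma x$ is thus stable under generisation in $Z$. In a spectral space, a patch open set that is stable under generisation is open \cite{Hoc69}. So every patch open subset of $\Gamma x$ is open in $Z$, and the lemma follows.
\end{proof}

\section{Stabilisers of chains}\label{sec:stabilisers}

The stabiliser of a chain $x$ still surjects onto $\GL(V/V_x)$. Repeating the construction for this quotient leads to the following subgroups.

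\begin{definition}
A subgroup $H\leq\GL(V)$ is \emph{terminal} if it is the joint stabiliser of a flag $0=V_0\subsetneq\dots\subsetneq V_j=V$ and of a chain of lattices in each quotient $V_a/V_{a-1}$.
\end{definition}

\begin{lemma}\label{lem:terminal}
A terminal subgroup $H$ has an open normal subgroup $H^0$ such that $H/H^0$ is free abelian of finite rank and $H^0$ is the union of an increasing sequence of compact open subgroups.
\end{lemma}

\begin{proof}
The valuations of the determinants on the quotients $V_a/V_{a-1}$ define a continuous homomorphism $H\to\Z^j$. Let $H^0$ be its kernel. An element of $H$ shifts each of the given chains. An element of $H^0$ also preserves volumes, so it fixes every member of these chains.

Split the flag, so that $V=\bigoplus_aV_a/V_{a-1}$, and choose a member $M_a$ of the $a$-th chain. Let $H_i$ be the stabiliser in $H^0$ of the lattice $\bigoplus_a\pi^{ia}M_a$. This is a compact open subgroup of $H^0$. A block triangular matrix $h=(h_{ab})\in H^0$ lies in $H_i$ if and only if $h_{ab}M_b\subset\pi^{-i(b-a)}M_a$ for all $a<b$. So the $H_i$ increase and exhaust $H^0$.
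\end{proof}

\section{The proof of Theorem A modulo the three tools}\label{sec:proofA}

In this section we assume Propositions~\ref{prop:inherit}, \ref{prop:transfer} and~\ref{prop:vanish}.

\begin{proposition}\label{prop:reduce}
Let $\phi\colon G\to\GL(V)$ be a continuous, open and surjective homomorphism from a td-group, and let $Y$ be a $G$-space. If $\Wh(\phi^{-1}(H),Y)\simeq0$ for all terminal subgroups $H$, then $\Wh(G,Y)\simeq0$.
\end{proposition}

\begin{proof}
We use induction on $\dim V$. For $V=0$ the trivial group is terminal and there is nothing to prove.

Let $V\neq0$ and let $G$ act on $\cB$ and $X$ through $\phi$. For $x\in X$, the homomorphism $G_x\to\GL(V/V_x)$ is continuous, open and surjective. The preimage in $G_x$ of a terminal subgroup of $\GL(V/V_x)$ is the preimage of a terminal subgroup of $\GL(V)$. Hence $\Wh(G_x,Y)\simeq0$ by the induction hypothesis. By Proposition~\ref{prop:inherit}~a),
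\[
\Wh(G,Y\times G/G_x)\simeq\Wh(G,G\times_{G_x}Y)\simeq0 .
\]
There are finitely many orbits in $X$. So Lemma~\ref{lem:strata} gives a finite filtration of $X$ by closed invariant subsets whose successive differences are of the form $G/G_x$. Proposition~\ref{prop:inherit}~c) now yields $\Wh(G,Y\times X)\simeq0$. By Lemma~\ref{lem:acyclic} and Proposition~\ref{prop:transfer}, $\Wh(G,Y)$ is a retract of this spectrum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:inherit}~b) we may assume that there is a proper continuous homomorphism $\phi\colon G\to\Gamma:=\prod_s\GL_{n_s}(F_s)$.

Embed $G$ into $G\times\Gamma$ as the graph of $\phi$. The coset space is $Y:=\Gamma$, with the action $(g,\gamma)\cdot y=\gamma y\phi(g)^{-1}$. Proposition~\ref{prop:inherit}~a) gives
\[
\Wh(G,\pt)\simeq\Wh(G\times\Gamma,Y).
\]
Apply Proposition~\ref{prop:reduce} to the factors of $\Gamma$, one after the other. It remains to show that $\Wh(G\times H,Y)\simeq0$ whenever $H\leq\Gamma$ is a product of terminal subgroups.

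By Lemma~\ref{lem:terminal}, $H$ has an open normal subgroup $H^0=\bigcup_iH_i$ such that $H/H^0$ is free abelian of finite rank and the $H_i$ are compact open in $H$. Choose compact open subgroups $\Gamma_i\leq\Gamma$ containing $H_i$. The projection $Y\to\Gamma_i\backslash\Gamma$ is equivariant for $G\times H_i$. The stabiliser of $\Gamma_iy$ is $\phi^{-1}(y^{-1}\Gamma_iy)\times H_i$, which is compact open because $\phi$ is proper. So Proposition~\ref{prop:vanish} applies to $G\times H$ with the subgroups $G\times H_i$.
\end{proof}

For compact $U$, write $\mathrm G_b(U;R)$ for the $K$-groups of the abelian category of smooth $R[U]$-modules that are finitely generated over $R$. By Lemma~\ref{lem:compactregular} below and \cite{Bar15,AGH19}, the spectrum $K(\cD(U;R))$ is connective with these homotopy groups. This gives the following form of Theorem~\ref{thm:A}.

\begin{corollary}\label{cor:ss}
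Let $G$ be as in Theorem~\ref{thm:A}. Then $K_b(\cD(G;R))=0$ for $b<0$, and
\[
K_0(\cD(G;R))\cong\colim_{G/U\in\Or_\Cop(G)}\mathrm G_0(U;R).
\]
For every $G$-CW-model $E$ of $E_\Cop G$ there is a first quadrant spectral sequence
\[
E^1_{a,b}=\bigoplus_{\sigma}\mathrm G_b(G_\sigma;R)\ \Longrightarrow\ K_{a+b}(\cD(G;R)),
\]
where $\sigma$ runs over the orbits of $a$-cells of $E$.
\end{corollary}

The category $\cD(G;R)$ also has a description that does not mention generators.

\begin{proposition}\label{prop:intrinsic}
Suppose that $G$ admits a proper continuous homomorphism as in Theorem~\ref{thm:A}. A bounded complex $M$ of smooth representations lies in $\cD(G;R)$ if and only if all the functors $\Ext^i(M,-)$ commute with filtered colimits of smooth representations.
\end{proposition}

\begin{proof}
The condition is necessary by Lemma~\ref{lem:finite} below. Conversely, $G$ acts with compact open stabilisers on a product $E$ of extended buildings. The bounded complex $T=C_*(E)\otimes_\Z M$ is quasi-isomorphic to $M$. Its terms are sums of representations compactly induced from compact open subgroups.

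Each term of $T$ is a directed union of finite sums of basic representations, and these are finitely generated. As $T$ is bounded, it is the directed union of subcomplexes whose terms are such finite sums. By the hypothesis, the equivalence $M\simeq T$ factors through one of these subcomplexes. So $M$ is a retract of an object of $\cD(G;R)$.
\end{proof}

\begin{remark}\label{rem:cases}
We justify the three descriptions given in the introduction.
\begin{enumerate}[a)]
\item Let $R$ be regular with $\Q\subset R$. Then the modules $R[G/U]$ are finitely generated projective generators, and every basic representation has a finite resolution by finitely generated projectives. So $\cD(G;R)$ consists of the perfect complexes over the Hecke algebra.
\item Let $G$ be reductive and let $R$ be a commutative Noetherian $\Z[1/p]$-algebra. Then subrepresentations of finitely generated smooth representations are finitely generated \cite{Dat09,DHKM24}. So every finitely generated representation has a resolution by finite sums of basic ones. By Lemma~\ref{lem:finite} and Proposition~\ref{prop:intrinsic}, $\cD(G;R)$ consists of the bounded complexes with finitely generated cohomology.
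\item Let $G$ be a $p$-adic Lie group without elements of order $p$, such as $\GL_n(\Q_p)$ for $p>n+1$, and let $R$ be a field of characteristic $p$. For every open pro-$p$ subgroup $I$, the representation $\ind_I^GR$ is a compact generator of the derived category \cite{Sch15}. Every basic representation $\ind_U^GW$ is a retract of an iterated extension of these, with $I$ a Sylow subgroup of $U$. So $\cD(G;R)$ consists of the compact objects.
\end{enumerate}
\end{remark}

\section{The proof of Theorem B}\label{sec:proofB}

Let $k=\overline\F_p$. Let $\cR_n$ be the Grothendieck group of finite-dimensional representations of $\GL_n(\F_q)$ over $k$, and put $\cR=\bigoplus_{n\geq0}\cR_n$. Parabolic induction makes $\cR$ a graded ring. Explicitly, the product of $\chi\in\cR_n$ and $\chi'\in\cR_{n'}$ is induced from the stabiliser of an $n'$-dimensional subspace, which acts through the quotient by $\chi$ and through the subspace by $\chi'$.

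\begin{lemma}\label{lem:brauer}
The ring $\cR$ is commutative. The ring $\cR\otimes\C$ is a polynomial ring with one generator of degree $\deg f$ for each monic irreducible polynomial $f\neq t$ in $\F_q[t]$.
\end{lemma}

\begin{proof}
Brauer characters identify $\cR_n\otimes\C$ with the space of functions on the semisimple conjugacy classes of $\GL_n(\F_q)$. Taking characteristic polynomials, these classes correspond to the $q^{n-1}(q-1)$ monic polynomials $f$ of degree $n$ with $f(0)\neq0$. Let $\delta_f$ be the characteristic function of the class of $f$.

The value of $\chi\chi'$ at a semisimple element $s$ is $\sum_A\chi(s|_{\F_q^{n+n'}/A})\,\chi'(s|_A)$, where $A$ runs over the $s$-invariant subspaces of dimension $n'$. Counting these subspaces gives
\[
\delta_f\,\delta_g=\prod_h\binom{m_h(f)+m_h(g)}{m_h(f)}_{q^{\deg h}}\cdot\delta_{fg}.
\]
Here $h$ runs over the monic irreducible polynomials, $m_h$ denotes multiplicity, and the factors are Gaussian binomial coefficients. The coefficient is non-zero and symmetric in $f$ and $g$. So $\cR\otimes\C$ is the polynomial ring on the $\delta_h$ with $h\neq t$. Since $\cR$ is torsion-free, it is commutative.
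\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We use Corollary~\ref{cor:ss} with $E=\cB$, which is allowed by Lemma~\ref{lem:convex}. The orbit of a simplex $\sigma=(M_0,\dots,M_a)$ is determined by the numbers
\[
n_0=\dim_{\F_q}M_a/\pi M_0\geq0\quad\text{and}\quad n_i=\dim_{\F_q}M_{i-1}/M_i\geq1\quad(1\leq i\leq a).
\]
All such tuples with sum $n$ occur. The stabiliser $G_\sigma$ maps onto $\prod_i\GL_{n_i}(\F_q)$ with pro-$p$ kernel, and this kernel acts trivially on irreducible smooth representations over $k$. By d\'evissage \cite{Qui73},
\[
\mathrm G_b(G_\sigma;k)\cong\cR_{n_0}\otimes\dots\otimes\cR_{n_a}\otimes K_b(k).
\]

We now identify the differential on the row $b=0$. Omitting $M_i$ with $0<i<a$ induces the multiplication $\chi_i\otimes\chi_{i+1}\mapsto\chi_i\chi_{i+1}$. Omitting $M_a$ replaces $\chi_0$ by $\chi_a\chi_0$. Omitting $M_0$ replaces $\chi_0$ by $\chi_0\chi_1$, because $M_a/\pi M_1$ has the subspace $\pi M_0/\pi M_1\cong M_0/M_1$ with quotient $M_a/\pi M_0$. So this row is the part of internal degree $n$ of the normalised Hochschild complex of $\cR$, and
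\[
E^2_{a,0}=HH_a(\cR)_n .
\]
Since $\cR$ is commutative, $K_0(\cD(G;k))=HH_0(\cR)_n=\cR_n$. This proves a).

The groups $K_b(k)$ are torsion for $b>0$ \cite{Qui72}. Hence $K_a(\cD(G;k))\otimes\C\cong HH_a(\cR\otimes\C)_n$. By Lemma~\ref{lem:brauer}, this is the space of K\"ahler $a$-forms of internal degree $n$ on a polynomial ring. The monomial $a$-forms of multidegree $f$ correspond to the sets of $a$ distinct irreducible factors of $f$. This proves b).
\end{proof}

\section{The proof of the inheritance properties}\label{sec:inheritance}

It remains to prove the three propositions of Section~\ref{sec:background}. Basic sheaves need not be compact in the derived category, since compact open subgroups can have infinite cohomological dimension over $R$. The following weaker property will be enough.

For a compact group $U$ and a quasi-compact $U$-space $Y$, every quasi-compact open subset has a finite orbit. So $Y$ is the cofiltered limit of the finite $T_0$-quotients $Y_\alpha$ defined by the finite $U$-invariant lattices of quasi-compact open subsets.

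\begin{lemma}\label{lem:finite}\leavevmode
\begin{enumerate}[a)]
\item For $M\in\cD(G,Y)$, the functors $\Ext^i(M,-)$ commute with filtered colimits in $\Sh(G,Y)$.
\item For compact $U$ and quasi-compact $Y$, pullback induces an equivalence $\colim_\alpha\cD(U,Y_\alpha)\simeq\cD(U,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) We may assume $M=\ind_U^GW_A$. Induction and extension by zero are exact and have exact right adjoints. So $\Ext^i(M,N)$ equals the group $\Ext^i(W_A,N|_A)$ formed in $\Sh(U,A)$. Since $R$ is Noetherian, $W$ has a resolution by finite sums of modules $R[U/U']$ with $U'$ open. Each Ext-group depends on finitely many terms of it. This reduces the claim to the functors $\Ext^i(R_A,-)$ on $\Sh(U',A)$.

These functors are the cohomology of the topos of $U'$-equivariant sheaves on $A$. This topos is defined by the site of finite disjoint unions of the \'etale $U'$-spaces $U'\times_{U''}A''$ over $A$, where $U''\leq U'$ is open and $A''\subset A$ is quasi-compact, open and $U''$-invariant. The site has finite limits, and every covering has a finite subcovering. So the topos is coherent, and its cohomology commutes with filtered colimits \cite[VI.5]{SGA4}.

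b) Every basic sheaf on $Y$ is pulled back from some $Y_\alpha$, so only full faithfulness needs proof. The reduction in a) is compatible with pullback. Objects, morphisms and finite coverings in the site above are given by finitely many quasi-compact open sets. So this site is the filtered colimit of the corresponding sites for the $Y_\alpha$. The cohomology of a pulled back sheaf is then the colimit of the cohomology groups at the finite stages \cite[VI.8.7]{SGA4}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inherit}]
a) The map $G\to G/H$ has continuous sections over compact open subsets. So $G\times_HY$ is a $G$-space. Restriction to the fibre $Y$ is an equivalence $\Sh(G,G\times_HY)\to\Sh(H,Y)$, whose inverse sends an \'etale space $E$ to $G\times_HE$. We compare basic sheaves.

Let $\ind_U^GW_A$ be basic on $G\times_HY$. The image of $A$ in $G/H$ is a finite union of open $U$-orbits. After splitting $A$ and conjugating, we may assume that $A=U\times_{U\cap H}A_0$ with $A_0\subset Y$ quasi-compact and open. The corresponding sheaf on $Y$ is then $\ind_{U\cap H}^HW_{A_0}$.

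Conversely, let $\ind_{U_0}^HW_{A_0}$ be basic on $Y$. Choose a compact open subgroup of $G$ containing $U_0$. In it choose an open normal subgroup $N$ such that $N\cap H$ lies in $U_0$ and acts trivially on $W$. Put $U=NU_0$. Then $U\cap H=U_0$, and $W$ extends to $U$ with $N$ acting trivially. So the given sheaf arises as above. Hence $\cD(G,G\times_HY)\simeq\cD(H,Y)$.

Now let $S$ be a universal $G$-set. It is also a universal $H$-set, because every compact subgroup of $G$ lies in a compact open one. We have $S^{a+1}\times(G\times_HY)=G\times_H(S^{a+1}\times Y)$, compatibly with the simplicial structure. This gives the claim for $\Wh$.

b) Consider the projections $f_i\colon G/G_i\to\pt$ and $f_{ij}\colon G/G_i\to G/G_j$. Every compact subgroup lies in some $G_i$, so every basic sheaf is in the image of some $f_{i!}$. The set $G/G_i\times G/G_i$ is the increasing union of the sets $G/G_i\times_{G/G_j}G/G_i$. Hence $f_i^*f_{i!}N=\colim_jf_{ij}^*f_{ij!}N$ for every sheaf $N$. For basic $M$ and $N$, adjunction and Lemma~\ref{lem:finite}~a) give
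\[
\map(f_{i!}M,f_{i!}N)\simeq\colim_j\map(f_{ij!}M,f_{ij!}N).
\]
This proves the claim for $\cD$. Applying it to the spaces $S^{a+1}\times Y$ and using a) gives the claim for $\Wh$.

c) Let $j\colon O\to Y$ and $i\colon Z:=Y\setminus O\to Y$ be the inclusions. The functors $j_!$ and $i^*$ preserve basic sheaves and commute with the functors $f_!$. So it suffices to show that
\[
\cD(G,O)\xrightarrow{\ j_!\ }\cD(G,Y)\xrightarrow{\ i^*\ }\cD(G,Z)
\]
is a Verdier sequence up to idempotent completion, and to apply this to the spaces $S^{a+1}\times Y$.

The functor $j_!$ is fully faithful and $i^*j_!=0$. Every $U$-invariant quasi-compact open subset of $Z$ has the form $A\cap Z$ with $A\subset Y$ quasi-compact and open. Replacing $A$ by the finite union $UA$, we see that every basic sheaf on $Z$ is the restriction of one on $Y$.

It remains to compute mapping spectra in the quotient. Let $N=\ind_U^GW_A$ be basic on $Y$. Then $j_!j^*N$ is the directed union of the basic sheaves $N_\beta=\ind_U^GW_{A_\beta}$, where $A_\beta$ runs over the $U$-invariant quasi-compact open subsets of $A\cap O$. For $M\in\cD(G,Y)$, Lemma~\ref{lem:finite}~a) gives
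\[
\colim_\beta\map(M,N/N_\beta)\simeq\map(M,i_*i^*N)\simeq\map(i^*M,i^*N).
\]
In particular, the ind-object $(N/N_\beta)_\beta$ is right orthogonal to $\cD(G,O)$. The fibre of the map from $N$ to it lies in $\operatorname{Ind}\cD(G,O)$. So the left hand side is the mapping spectrum from $M$ to $N$ in the Verdier quotient. As the basic sheaves generate, the functor from the quotient to $\cD(G,Z)$ is fully faithful.
\end{proof}

\section{The transfer}\label{sec:transfer}

\begin{lemma}\label{lem:cech}
Let $\mathcal A$ be a $G$-invariant basis of quasi-compact open subsets of $Y$ that is closed under binary intersections. Then $\cD(G,Y)$ is generated by the basic sheaves $\ind_U^GW_A$ with $A\in\mathcal A$.
\end{lemma}

\begin{proof}
Let $\ind_U^GW_A$ be any basic sheaf. Cover $A$ by finitely many members of $\mathcal A$ contained in $A$. Their $U$-orbits are finite, so we may assume that $U$ permutes them. The alternating \v Cech complex of this cover is a finite $U$-equivariant resolution of $W_A$. Its terms are finite sums of sheaves $\ind_{U_I}^U(W\otimes\operatorname{sgn})_{A_I}$. Here $I$ is a non-empty set of members of the cover, $U_I$ is its stabiliser, and $A_I\in\mathcal A$ is its intersection.
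\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Let $p\colon Y\times X\to Y$ be the projection. Since $X$ is quasi-compact, $p^*$ preserves basic sheaves. We construct a left inverse.

For $N\in\Sh(G,Y\times X)$ and a simplex $\sigma$ of $\cB$, let $N_\sigma$ be the restriction of $N$ to $Y\times\{x_\sigma\}$, regarded as a sheaf on $Y$. If $\tau$ is a face of $\sigma$, then every open set containing $x_\sigma$ contains $x_\tau$. This gives maps $N_\sigma\to N_\tau$ that are compatible with composition. Their alternating sums make
\[
C_a(N):=\bigoplus_{\dim\sigma=a}N_\sigma
\]
into a bounded chain complex. It is a complex in $\Sh(G,Y)$, because the simplices of $\cB$ form a smooth $G$-set. The functor $C_*$ is exact. It commutes with the functors $f_!$, and in particular with induction.

Let $A\subset Y$ be quasi-compact and open, and let $A'\subset X$ belong to the basis in Definition~\ref{def:acyclic}. If both are $U$-invariant, then
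\[
C_*(\ind_U^GW_{A\times A'})=\ind_U^G\bigl(W_A\otimes_\Z C_*(\cB_{A'})\bigr).
\]
This complex is zero if $\cB_{A'}$ is empty. Otherwise the augmentation is a quasi-isomorphism from it to $\ind_U^GW_A$. By Lemma~\ref{lem:cech}, $C_*$ therefore maps $\cD(G,Y\times X)$ to $\cD(G,Y)$.

Finally, $C_*(p^*M)=M\otimes_\Z C_*(\cB)$, and the augmentation is a natural quasi-isomorphism from this complex to $M$. Replacing $Y$ by $S\times Y$ for smooth $G$-sets $S$, we obtain natural transformations
\[
\mathbf K_Y\to\mathbf K_{Y\times X}\to\mathbf K_Y
\]
whose composite is equivalent to the identity. Passing to the cofibres of the assembly maps proves the proposition.
\end{proof}

\section{The vanishing of the Nil-terms}\label{sec:nil}

\begin{definition}
Consider small stable $\infty$-categories with bounded t-structures. The class of \emph{regular} ones is the smallest class that contains those with Noetherian heart and is closed under filtered colimits along t-exact functors.
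\end{definition}

\begin{lemma}\label{lem:regular}\leavevmode
\begin{enumerate}[a)]
\item Direct sums of regular categories are regular.
\item Let $\cE\to\cC$ be a conservative t-exact functor between categories with bounded t-structures. If $\cC$ is regular, then so is $\cE$.
\item The negative $K$-groups of a regular category vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we check Noetherian hearts and then filtered colimits.

a) Finite products preserve Noetherian hearts and commute with filtered colimits in each variable. A direct sum is a filtered colimit of finite products.

b) A conservative exact functor of abelian categories preserves strict inclusions of subobjects. So if the heart of $\cC$ is Noetherian, then so is that of $\cE$. If $\cC=\colim_i\cC_i$, then $\cE=\colim_i\cE\times_\cC\cC_i$. These fibre products have bounded t-structures, and their projections to the $\cC_i$ are conservative and t-exact.

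c) For Noetherian hearts this is \cite[Theorem~1.2]{AGH19}, and $K$-theory commutes with filtered colimits.
\end{proof}

\begin{lemma}\label{lem:compactregular}
Let $U$ be compact and let $Y$ be a $U$-space. Then $\cD(U,Y)$ is closed under the standard truncation functors, and it is regular. If $Y$ is a finite $T_0$-space, then its heart consists of the sheaves whose stalks are finitely generated over $R$.
\end{lemma}

\begin{proof}
Suppose first that $Y$ is finite. The sheaves with finitely generated stalks form a Noetherian Serre subcategory of $\Sh(U,Y)$, which contains the basic sheaves. Each such sheaf has a finite filtration whose subquotients are supported on single orbits. These subquotients have the form $\ind_{U_y}^UW_{\{y\}}$. If $A$ is the smallest open set containing $y$, then $W_{\{y\}}=W_A/W_{A\setminus\{y\}}$. So $\cD(U,Y)$ consists exactly of the bounded complexes whose cohomology has finitely generated stalks.

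The case of quasi-compact $Y$ follows from Lemma~\ref{lem:finite}~b), since pullback is exact. In general, $\cD(U,Y)$ is the directed union of the categories $\cD(U,A)$, where $A$ runs over the invariant quasi-compact open subsets.
\end{proof}

\begin{lemma}\label{lem:abelian}
Let $\Lambda\cong\Z^j$ act on a regular category $\cC$ by t-exact automorphisms. Then $K(\cC)_{h\Lambda}\to K(\cC_{h\Lambda})$ is an equivalence.
\end{lemma}

\begin{proof}
This is the assembly map, relative to the trivial family, for the functor $\Lambda/\Lambda'\mapsto K(\cC_{h\Lambda'})$. Bunke, Kasprowski and Winges \cite{BKW21} show that for finitely generated abelian groups, and for arbitrary stable coefficients $\cC$, the assembly map relative to the virtually cyclic subgroups is an equivalence. By the transitivity principle \cite{LR05}, we may therefore assume that $\Lambda$ is infinite cyclic, generated by an automorphism $\alpha$.

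Let $\Nil(\cC,\alpha)$ be the thick subcategory generated by the pairs $(c,0)$ inside the category of pairs $(c,\,u\colon\alpha c\to c)$. We use the twisted Bass--Heller--Swan decomposition of Kirstein and Kremer \cite{KK24}. It identifies the cofibre of the assembly map, up to a shift, with the sum of the cofibres of the two maps
\[
K(\cC)\to K(\Nil(\cC,\alpha^{\pm1})),\qquad c\mapsto(c,0).
\]

Since $\alpha$ is t-exact, the category of all pairs has a bounded t-structure whose heart consists of the pairs in the heart of $\cC$. In this heart, the pairs with nilpotent $u$ form a Serre subcategory. Filtering by the images of the powers of $u$ shows that they are exactly the iterated extensions of pairs $(c,0)$. So $\Nil(\cC,\alpha)$ consists of the pairs with nilpotent cohomology, and it inherits a bounded t-structure.

The theorem of the heart \cite{Bar15} and d\'evissage \cite{Qui73} now show that $K(\cC)\to K(\Nil(\cC,\alpha))$ is an isomorphism on homotopy groups in degrees $\geq0$. The forgetful functor $\Nil(\cC,\alpha)\to\cC$ is conservative and t-exact. So in negative degrees both sides vanish by Lemma~\ref{lem:regular}. The same argument applies to $\alpha^{-1}$.
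\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanish}]
Let $S$ be a smooth $G$-set and put $Y'=S\times Y$. By hypothesis, $Y'$ is, as a $G_i$-space, a disjoint union of spaces $G_i\times_UY_U$ with $U$ compact open. By Proposition~\ref{prop:inherit}~a) and Lemmas~\ref{lem:regular} and~\ref{lem:compactregular}, the category $\cD(G_i,Y')$ is regular for the standard t-structure and $\Wh(G_i,Y')\simeq0$. Since induction is exact, Proposition~\ref{prop:inherit}~b) shows that $\cD(G^0,Y')$ is regular and that $\Wh(G^0,Y')\simeq0$.

Regard $\Lambda=G/G^0$ as a smooth $G$-set with a commuting action of $\Lambda$. Then $\Lambda$ acts by t-exact automorphisms on the regular category
\[
\cC:=\cD(G,\Lambda\times Y')\simeq\cD(G^0,Y').
\]
The projection $f\colon\Lambda\to\pt$ induces a functor $\cC_{h\Lambda}\to\cD(G,Y')$. We claim that it is an equivalence.

Every compact subgroup of $G$ lies in $G^0$, because $\Lambda$ is torsion-free. So every basic sheaf on $Y'$ is in the image. For basic $M,N\in\cC$ we have $f^*f_!N=\bigoplus_{\lambda\in\Lambda}\lambda N$. Lemma~\ref{lem:finite}~a) therefore gives
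\[
\map(f_!M,f_!N)\simeq\bigoplus_{\lambda\in\Lambda}\map(M,\lambda N).
\]
The right hand side is the mapping spectrum in $\cC_{h\Lambda}$. This proves the claim.

By Lemma~\ref{lem:abelian}, the natural map $\mathbf K_{\Lambda\times Y}(S)_{h\Lambda}\to\mathbf K_Y(S)$ is thus an equivalence for every $S$. Homotopy orbits commute with realisations and cofibres. Hence
\[
\Wh(G,Y)\simeq\Wh(G,\Lambda\times Y)_{h\Lambda}\simeq\Wh(G^0,Y)_{h\Lambda}\simeq0 .\qedhere
\]
\end{proof}

All three propositions of Section~\ref{sec:background} are now established, and with them Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{thebibliography}{DHKM24}

\bibitem[AGH19]{AGH19} B.~Antieau, D.~Gepner and J.~Heller, \emph{$K$-theoretic obstructions to bounded $t$-structures}, Invent. Math. \textbf{216} (2019).

\bibitem[Bar15]{Bar15} C.~Barwick, \emph{On exact $\infty$-categories and the Theorem of the Heart}, Compos. Math. \textbf{151} (2015).

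\bibitem[BGT13]{BGT13} A.~Blumberg, D.~Gepner and G.~Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. \textbf{17} (2013).

\bibitem[BKW21]{BKW21} U.~Bunke, D.~Kasprowski and C.~Winges, \emph{On the Farrell--Jones conjecture for localising invariants}, arXiv:2111.02490.

\bibitem[BL23a]{BL23a} A.~Bartels and W.~L\"uck, \emph{Algebraic $K$-theory of reductive $p$-adic groups}, arXiv:2306.03452.

\bibitem[BL23b]{BL23b} A.~Bartels and W.~L\"uck, \emph{Inheritance properties of the Farrell--Jones Conjecture for totally disconnected groups}, preprint, 2023.

\bibitem[Dat00]{Dat00} J.-F.~Dat, \emph{On the $K_0$ of a $p$-adic group}, Invent. Math. \textbf{140} (2000).

\bibitem[Dat09]{Dat09} J.-F.~Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu \textbf{8} (2009).

\bibitem[DHKM24]{DHKM24} J.-F.~Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. \textbf{37} (2024).

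\bibitem[DL98]{DL98} J.~F.~Davis and W.~L\"uck, \emph{Spaces over a category and assembly maps in isomorphism conjectures in $K$- and $L$-theory}, $K$-Theory \textbf{15} (1998).

\bibitem[EG23]{EG23} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, 2023.

\bibitem[Hoc69]{Hoc69} M.~Hochster, \emph{Prime ideal structure in commutative rings}, Trans. Amer. Math. Soc. \textbf{142} (1969).

\bibitem[KK24]{KK24} D.~Kirstein and C.~Kremer, \emph{A twisted Bass--Heller--Swan decomposition for localising invariants}, preprint, 2024.

\bibitem[Kno17]{Kno17} S.~Knopf, \emph{Acylindrical actions on trees and the Farrell--Jones Conjecture}, arXiv:1704.05671.

\bibitem[KNP24]{KNP24} A.~Krause, T.~Nikolaus and P.~P\"utzst\"uck, \emph{Sheaves on manifolds}, lecture notes, 2024.

\bibitem[KT06]{KT06} S.~Keel and J.~Tevelev, \emph{Geometry of Chow quotients of Grassmannians}, Duke Math. J. \textbf{134} (2006).

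\bibitem[Leh26]{Leh26} G.~Lehner, \emph{Algebraic $K$-theory of stably compact spaces}, arXiv:2602.18245.

\bibitem[LR05]{LR05} W.~L\"uck and H.~Reich, \emph{The Baum--Connes and the Farrell--Jones conjectures in $K$- and $L$-theory}, Handbook of $K$-theory, Springer, 2005.

\bibitem[Qui72]{Qui72} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. \textbf{96} (1972).

\bibitem[Qui73]{Qui73} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Sch15]{Sch15} P.~Schneider, \emph{Smooth representations and Hecke modules in characteristic $p$}, Pacific J. Math. \textbf{279} (2015).

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 2}, Lecture Notes in Math. 270, Springer, 1972.

\bibitem[Tim23]{Tim23} J.~Timmins, \emph{Coherence of augmented Iwasawa algebras}, Adv. Math. (2023).

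\bibitem[Wal78]{Wal78} F.~Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. \textbf{108} (1978).

\bibitem[Wer01]{Wer01} A.~Werner, \emph{Compactification of the Bruhat--Tits building of PGL by lattices of smaller rank}, Doc. Math. \textbf{6} (2001).

\end{thebibliography}

\end{document}
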